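\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ni}{\mathring{\mathcal N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Arctic curves for general surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an arctic curve theorem for gradient variational problems in $\R^2$ which uses no integrability and no smoothness of the surface tension. It applies to Lipschitz height functions on $\Z^2$ with arbitrary convex nearest-neighbor interaction. For smooth elliptic surface tensions we also prove that the tangent plane method of Kenyon and Prause describes the liquid region of every polygon with extremal boundary values.
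\end{abstract}

\section{Introduction}

Let $\N\subset\R^2$ be a compact convex polygon with interior $\Ni$. Let the \emph{surface tension} $\sigma:\N\to\R$ be continuous, and strictly convex in $\Ni$. We study the minimizer $h$ of
\be\label{var}
\int_\Omega\sigma(\nabla h)\,dx,\qquad \nabla h\in\N\ \text{a.e.},\qquad h|_{\partial\Omega}=h_0.
\ee
Put $H(e)=\max_{p\in\N}p\cdot e$. The constraint gives $h(b)-h(a)\le H(b-a)$ on every segment $[a,b]\subset\overline\Omega$. A segment is \emph{extremal} if equality holds for one of its two orientations. We assume that $\Omega$ is a bounded domain, that $\partial\Omega$ consists of disjoint simple polygons with $n$ corners in total, that $h_0$ has an extension obeying the constraint, and that every side is extremal. The Aztec diamond, the boxed plane partition and domain wall boundary conditions all lead to data of this kind.

For dimer models the minimizer splits into flat frozen facets and a curved liquid region, separated by an \emph{arctic curve}. The known descriptions of this curve rest on exact solvability. We show that the basic picture follows from convexity and one local condition on $\sigma$.

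For every $\sigma$, the part of the minimizer whose slope is a vertex of $\N$ consists of finitely many facets. They are bounded by convex arcs and lie in planes through corners of the boundary (Theorem \ref{facets}). This does not say that there are any facets, and for some $\sigma$ there are none. We call a vertex $p$ of $\N$ \emph{rounded} if
\[
\tau_p(\xi)=\lim_{\eps\downarrow0}\frac{\sigma(p+\eps\xi)-\sigma(p)}{\eps}
\]
is finite on the open cone spanned by $\Ni-p$, and $\tau_p(\xi+\xi')<\tau_p(\xi)+\tau_p(\xi')$ for nonparallel $\xi,\xi'$ in that cone. Geometrically, the free energy (the Legendre dual of $\sigma$) has a facet of slope $p$, and this facet has no corners.

Our main result, Theorem \ref{arctic}, is that rounded vertices produce an arctic curve. In domains of Aztec diamond or hexagon type, the minimizer is frozen at every corner, and the corner facets are cut off by an inscribed convex curve of class $C^1$. Theorem \ref{freeze} is the counterpart for arbitrary polygons.

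For smooth elliptic $\sigma$, Kenyon and Prause \cite{KP} showed that the tangent planes of $h$ move $\kappa$-harmonically, where $\kappa=\sqrt{\det D^2\sigma}$. To turn this local fact into a solution of \eqref{var}, one must know beforehand the surface that parameterizes the planes, and the planes along its boundary. Theorem \ref{cover} describes both. The surface is a branched cover of the slope domain of degree at most $n-2$, and each boundary plane passes through a corner. For a quadrilateral, \eqref{var} reduces to one linear Dirichlet problem (Corollary \ref{dirichlet}).

\paragraph{Earlier work.}
The first arctic curves were those of the Aztec diamond \cite{JPS} and the hexagon \cite{CLP}. Kenyon and Okounkov \cite{KO} treated lozenge tilings of a large class of polygons. Astala, Duse, Prause and Zhong \cite{ADPZ} developed the theory for dimer surface tensions in general, including properness of the gradient map and a classification of frozen boundaries. Their conclusions are finer than ours, but depend on $\det D^2\sigma$ being constant. The tangent plane method has been carried out for dimer and five-vertex examples in \cite{KP2,KP3,Ku}.

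For the six-vertex model, Aggarwal \cite{Ag} made the tangent method of Colomo and Sportiello \cite{CS} rigorous at the ice point, and Mucciconi and Vijay \cite{MV} did so for weights $a,b\le c$. Bufetov and Obukhov \cite{BO} found the limit shape of alternating sign matrices, and Bufetov \cite{Bu} has announced an extension to other weights. All of these use exact formulas.

For general $\sigma$, smooth off a finite set, the closest work is the regularity theory of De Silva and Savin \cite{DSS}. Lemma \ref{crease} and Proposition \ref{comparison} are nonsmooth versions of their results on propagation of singularities and uniqueness. Our counting of critical points follows Rad\'o \cite{Ra} and Alessandrini \cite{Al}.

\paragraph{Probabilistic applications.}
Sheffield \cite{Sh} and Lammers and Tassy \cite{LT} proved a variational principle with strictly convex $\sigma$ for large classes of random surfaces. For most of these no formula for $\sigma$ is known, which is why we avoid smoothness assumptions. Roundedness concerns only a dilute system of level lines, and can be checked without solving the model. Section \ref{examples} does this for Lipschitz height functions with any convex nearest-neighbor interaction.

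Our statements concern the limit shape, not freezing at the level of single edges. We do not prove strict convexity of the arcs, and in general polygons we do not classify the points where arcs meet.

\section{Saddle functions}

We speak of \emph{vertices} and \emph{edges} of $\N$, and of \emph{corners} and \emph{sides} of $\Omega$. A \emph{plane} is an affine function $\ell$. It passes through the corner $v$ if $\ell(v)=h_0(v)$.

A function is \emph{admissible} in a bounded open set $U$ if it is continuous on $\overline U$, locally Lipschitz in $U$, and has gradient in $\N$ a.e. It is \emph{minimal} if it minimizes $\int_U\sigma(\nabla h)$ among admissible functions with its boundary values. Minimality passes to open subsets. It is preserved by the dilations $\eps h(x/\eps)$ and by the reflection $-h(-x)$. We freely make linear changes of coordinates, and subtract a plane from $h$ while translating $\N$.

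\paragraph{Level sets.}
A continuous function $f$ on $U$ is \emph{saddle} if, for every plane $\ell$, the function $f-\ell$ obeys the maximum and minimum principles on all relatively compact open subsets of $U$.

\begin{lemma}\label{convex}
If $f\ge0$ is saddle in a convex open set, then every component of $\{f>0\}$ is convex.
\end{lemma}

\begin{proof}
It suffices to show that if $f>0$ on $[a,b]\cup[b,c]$, with $a,b,c$ not collinear, then $f>0$ on $[a,c]$. Prolong the two segments slightly to $[a',b]$ and $[b,c']$. Let $\ell$ vanish on $[a',c']$, with $\ell(b)>0$. For small $\eps>0$ we have $f\ge\eps\ell$ on the boundary of the triangle $a'bc'$, and hence inside it.
\end{proof}

We say that $f$ has a \emph{crossing} at $x$ if there are four short segments issuing from $x$ on which, in cyclic order, $f-f(x)$ is alternately positive and negative. If the two negative segments lie in one component of $\{f<f(x)\}$, they close up to a Jordan curve which separates the two positive ones. The same holds with the signs exchanged. This gives two facts.
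\begin{enumerate}
\item[(C1)] For at least one sign, the two segments of that sign lie in different components of $\{f\ne f(x)\}$.
\item[(C2)] If $f$ is continuous on a closed topological disk and saddle inside it, this holds for both signs. Indeed, every component then reaches the boundary.
\end{enumerate}

\begin{lemma}\label{count}
Let $f$ be continuous on $\overline\Omega$, saddle in $\Omega$ and affine on each side. For any $p$, there are at most $n-2$ points near which $f$ is smooth and at which $\nabla f=p$ and $\det D^2f\ne0$. If $\Omega$ is simply connected there are at most $n/2-1$.
\end{lemma}

\begin{proof}
Take finitely many such points $x_i$. They move smoothly with $p$, and the values $f(x_i)-p\cdot x_i$ have distinct gradients $-x_i$ in $p$. After moving $p$ we may thus assume that these values are distinct, and that $f-p\cdot x$ is nonconstant on each side. We may also take $p=0$. Since $f$ is saddle, each $x_i$ is a crossing.

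At most $n/2$ corners are local minima of $f|_{\partial\Omega}$, and each component of $\{f<c\}\subset\overline\Omega$ contains one. Call two of these corners equivalent if they are equal or lie in the same component. This partition coarsens as $c$ increases. It coarsens strictly at $c=f(x_i)$ if the negative segments at $x_i$ lie in different components, so this occurs for at most $n/2-1$ indices. The same bound holds for positive segments. Now apply (C1) or (C2).
\end{proof}

\paragraph{Creases.}
A fold between two slopes on one edge of $\N$ continues to the boundary.

\begin{lemma}\label{crease}
Let $h$ be admissible and saddle in $U\ni0$, with $h(0)=0$. Let $q_1\ne q_2$ lie on an edge of $\N$ with outer normal $e$, and suppose that
\[
h(x)\ge\max(q_1\cdot x,q_2\cdot x)-o(|x|).
\]
Let $z$ be the first point of $\partial U$ on the ray from $0$ in direction $-e$. Then $h(0)-h(z)=H(-z)$. If $U=\Omega$ and $h$ is affine on each side, then $z$ is a corner and $h$ is not affine near $z$.
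\end{lemma}

By reflection, the analogous statement holds in direction $+e$ when $h\le\min(q_1\cdot x,q_2\cdot x)+o(|x|)$.

\begin{proof}
Take $e=(1,0)$ and $f=h-\frac12(q_1+q_2)\cdot x$. Then $f$ is nonincreasing in $x_1$, and $f\ge2c|x_2|-o(|x|)$ for some $c>0$. Hence, for small $r$,
\be\label{valley}
f(x_1,x_2)\ge c|x_2|\qquad(x_1\le0,\ |x_2|\le r),
\ee
on each horizontal line from $x_1=0$ up to its first point in $\partial U$.

Let $[a,0]\times\{0\}$ be the maximal subsegment of $[z,0]$ ending at $0$ on which $f=0$. Suppose that $(a,0)\ne z$. Decrease $r$ so that $[a-r,r]\times[-r,r]\subset U$, and put $m(x_1)=\min_{|x_2|\le r}f(x_1,x_2)$. For $x_1$ in a neighborhood of $[a,0]$ the minimum is not attained at $x_2=\pm r$. So $m$ is concave there, since otherwise $f$ minus an affine function of $x_1$ would violate the minimum principle on a rectangle. Also $m$ is nonincreasing, and its right derivative at $0$ vanishes. Thus $m=0$ a little to the left of $a$. By \eqref{valley} this contradicts maximality.

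So $f=0$ on $[z,0]$, which is the first claim. By \eqref{valley}, $f$ is not affine near $z$, nor on a side crossing the ray at $z$. This gives the second.
\end{proof}

\begin{proposition}\label{comparison}
Minimal functions are saddle. If $h,h'$ are minimal in $U$ and $h\le h'$ on $\partial U$, then $h\le h'$ in $U$.
\end{proposition}

\begin{proof}
Let $h=\ell$ on the boundary of a nonempty open set $V\subset U$, where $\ell$ has slope $p$. The mean of $\nabla h$ over $V$ is then $p$. If $p\in\Ni$, Jensen's inequality and strict convexity give $h=\ell$ in $V$. If $p\notin\Ni$, then $h-\ell$ is monotone in some direction, and again $h=\ell$ in $V$. So $h$ is saddle.

Suppose that $V=\{h>h'\}$ is nonempty. Both functions are minimal in $V$ with the same boundary values, so $\sigma$ is affine on $[\nabla h,\nabla h']$ a.e.\ in $V$. Hence there is a point $y\in V$ where both are differentiable and their gradients are distinct points of one edge. Let $a=h(y)-h'(y)>0$. The functions $g=\max(h',h-a)$ and $\min(h'+a,h)$ equal $h$ on $\partial V$, and their energies have the same sum as those of $h$ and $h'$. So $g$ is minimal in $V$. Lemma \ref{crease}, applied to $g$ at $y$, gives $z\in\partial V$ with
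\[
h(z)=g(z)=h(y)-a-H(y-z)\le h(z)-a,
\]
a contradiction.
\end{proof}

\paragraph{Smooth approximation.}
The convex functions
\[
\sigma^{(k)}(p)=\min_{q\in\N}\big(\sigma(q)+k|p-q|^2\big)
\]
increase to $\sigma$ on $\N$ and to $+\infty$ elsewhere. Let $\sigma_k$ be the sum of $|p|^2/k$ and a sufficiently fine symmetric mollification of $\sigma^{(k)}$. Then $\sigma_k\ge\sigma^{(k)}$ is smooth and uniformly convex on $\R^2$, with bounded Hessian. It converges to $\sigma$ uniformly on $\N$, and in $C^\infty_{\rm loc}$ on any open set where $\sigma$ is smooth.

Let $h_k$ minimize $\int_\Omega\sigma_k(\nabla h_k)$ with boundary values $h_0$ and no constraint. It is continuous on $\overline\Omega$, smooth in $\Omega$, and solves
\be\label{EL}
\operatorname{tr}\big(D^2\sigma_k(\nabla h_k)\,D^2h_k\big)=0.
\ee
In particular it is saddle.

We recall the local structure of a nonaffine solution of such an equation in a connected planar domain \cite{HW}. At each point, the solution minus its tangent plane is, to leading order and in suitable linear coordinates, a nonzero homogeneous harmonic polynomial of degree at least $2$. So this difference has a crossing. The gradient map is open, discrete and orientation reversing, and its local degree is $-1$ exactly where the Hessian is invertible.

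Let $P$, the set of \emph{frozen slopes}, consist of the vertices of $\N$ and the points of $\partial\N$ at which $\sigma$ has a subgradient. The next lemma does not use extremality of the sides.

\begin{lemma}\label{approx}
Problem \eqref{var} has a unique minimizer $h$, and $h_k\to h$ uniformly. Along a subsequence, $\nabla h_k\to\nabla h$ a.e.\ on the set where $\nabla h$ is in $\Ni$ or is a vertex. If $P$ is finite, this also holds on $\{\nabla h\in P\}$.
\end{lemma}

\begin{proof}
The upper limit of the energies of the $h_k$ is at most the infimum in \eqref{var}. Since $\sigma_k\ge\min\sigma+k\dist(\cdot,\N)^2$, their Dirichlet integrals are bounded. The Courant--Lebesgue lemma and the maximum principle make them equicontinuous.

Let $h$ be a subsequential limit, and $\nu_x$ the Young measure of the gradients. Using $\sigma_k\ge\sigma^{(j)}$ for $k\ge j$ and letting $j\to\infty$, we see that $\nu_x$ is supported in $\N$ and that $\iint\sigma\,d\nu_x\,dx$ is at most the infimum. By Jensen's inequality $h$ is minimal, and $\int\sigma\,d\nu_x=\sigma(\nabla h(x))$ a.e. Uniqueness follows from Proposition \ref{comparison}.

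It remains to see that $\nu_x$ is a point mass in the stated cases. This is clear when its mean is a vertex. Otherwise $\sigma$ has a supporting plane at the mean, and $\nu_x$ is carried by the contact set. That set is a point or a segment contained in $P$, and a segment is excluded in the stated cases.
\end{proof}

From now on we use this subsequence.

\section{Facets}

\paragraph{Tangent planes and corners.}
A tangent plane whose slope is close to $\partial\N$ passes close to a corner. This is a stability property of critical values, similar in spirit to the stability of persistence diagrams \cite{CEH}.

\begin{lemma}\label{corner}
Let $\tilde h$ be continuous on $\overline\Omega$ and saddle in $\Omega$, with boundary values $h_0$. Let $\ell$ be a plane of slope $q$ such that $\tilde h-\ell$ vanishes and has a crossing at $y\in\Omega$. Then some corner $v$ satisfies
\[
|h_0(v)-\ell(v)|\le2\|\tilde h-h\|_\infty+2\operatorname{diam}(\Omega)\dist(q,\R^2\setminus\N).
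\]
\end{lemma}

\begin{proof}
Let $\ell'$ be a plane of slope $p\notin\N$ with $\ell'(y)=\ell(y)$. Put $f=\tilde h-\ell$ and $g=h-\ell'$, and let $\eps>\|f-g\|_\infty$. It suffices to find a corner with $|g(v)|\le\eps$. Suppose there is none.

Since $p\notin\N$, we can choose coordinates in which no side is vertical and $\partial_2g\ge\delta>0$ a.e. Let $S$ be the component of $\{|g|\le\eps\}\subset\overline\Omega$ containing $y$. The map $\Phi=(x_1,g)$ is a local homeomorphism in $\Omega$. Near a point of $S\cap\partial\Omega$ it maps $\overline\Omega$ homeomorphically onto a neighborhood in a half-plane. The line bounding this half-plane is not horizontal, since otherwise the whole side, with its corners, would lie in $S$.

By compactness, the level curves of $g$ in $S$ are therefore graphs over the $x_1$-axis which end on sides and vary continuously with the level. Their ends never reach a corner. So $\Phi$ maps $S$ homeomorphically onto a trapezoid with horizontal sides at heights $\pm\eps$.

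Now $f>0$ on the top of $S$, $f<0$ on the bottom, and $f$ is affine on the two lateral sides. Thus $\{f>0\}\cap\partial S$ is connected. This contradicts (C2) at $y$.
\end{proof}

\paragraph{The frozen set.}
By a \emph{facet} we mean a region on which $h$ is affine and which, in suitable linear coordinates, has the form
\[
\{a<x_1<b,\ g_-(x_1)<x_2<g_+(x_1)\},\qquad g_+\text{ convex},\quad g_-\text{ concave}.
\]
The graphs of $g_\pm$ are its \emph{arcs}. Several facets may adjoin in the same plane. For a vertex $p$ let
\[
C_p=\{x:(q-p)\cdot x\ge0\text{ for all }q\in\N\}.
\]
This cone has interior, and $h-p\cdot x$ is nondecreasing in all its directions.

\begin{theorem}\label{facets}
The following hold up to sets of measure zero.
\begin{enumerate}
\item[(i)] For a vertex $p$, the set $\{\nabla h=p\}$ is the union of the sets $\{h=\ell\}$, where $\ell$ runs over the planes of slope $p$ through a corner.
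\item[(ii)] Each of these sets is a finite union of facets.
\item[(iii)] We have $\nabla h\in\Ni\cup P$. If $P$ is finite, then (i) holds for all $p\in P$.
\end{enumerate}
In particular, if $\sigma$ has infinite slope along the open edges of $\N$, then $\nabla h\in\Ni$ a.e.\ outside finitely many facets.
\end{theorem}

\begin{proof}
(i) At a.e.\ point of $\{\nabla h=p\}$, the tangent planes of $h_k$ converge to that of $h$. By Lemma \ref{corner} with $\tilde h=h_k$, the limit passes through a corner. (If $h_k$ is affine, its tangent plane passes through all corners.) Conversely, $\nabla h=p$ a.e.\ on $\{h=\ell\}$. The same proof gives the second part of (iii).

(ii) Let $f=h-\ell$. Choose the vertical direction in the interior of $C_p$ and parallel to no side. Cut $\Omega$ along the vertical lines through the corners and through the isolated zeros of $f|_{\partial\Omega}$. This gives finitely many trapezoids, possibly triangular. On the open top side of each, $f$ is positive throughout, negative throughout or zero throughout, and likewise on the bottom.

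Consider one trapezoid. If $f<0$ on top or $f>0$ on the bottom, it contains no zeros. Otherwise the zero set is $\{g_-(x_1)\le x_2\le g_+(x_1)\}$ with $g_-\le g_+$. The functions $g_\pm$ are continuous, because $f$ is continuous and is monotone in a cone of directions around the vertical.

Near a value of $x_1$ where $g_-<g_+$, the function $g_+$ is convex. This is clear if $f=0$ on top. If $f>0$ on top, apply Lemma \ref{convex} in the region above a short horizontal segment lying between the two graphs. Likewise $g_-$ is concave there. So $g_+-g_-$ is continuous, nonnegative, and locally convex where it is positive. It is therefore convex, and is positive on at most two intervals. These give the facets, and the rest of the zero set lies on a graph.

(iii) Let $h_{\min}$ and $h_{\max}$ be the least and greatest admissible extensions of $h_0$. Suppose $h_{\min}(x)<h_{\max}(x)$. Take a plane $\ell$ with slope $q\in\Ni$ which lies strictly between them at $x$. Then $g=\max(h_{\min},\min(h_{\max},\ell))$ is an admissible extension equal to $\ell$ near $x$.

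At a point $p\in\partial\N\setminus P$ there is no subgradient, so the derivative of $\sigma$ in direction $q-p$ is $-\infty$. The quotients
\[
\eps^{-1}\big(\sigma(\nabla h+\eps\nabla(g-h))-\sigma(\nabla h)\big)
\]
are bounded above, decrease as $\eps\downarrow0$, and have nonnegative integral. Hence $\nabla h\in\Ni\cup P$ a.e.\ near $x$.

At the remaining points $h=h_{\max}$. The value $h_{\max}(x)$ is the minimum of $h_0(y)+\int H(\gamma')$ over paths $\gamma$ in $\overline\Omega$ from a boundary point $y$ to $x$. Straightening the path gives $h_{\max}(x)=h_0(y)+H(x-y)$ for some $y\in\partial\Omega$ with $(y,x]\subset\Omega$.

If $y$ is not a corner, orient its side by a vector $e$ with $\partial_eh_0=H(e)$, and slide $y$ in direction $-e$. By subadditivity $h_0(y)+H(x-y)$ does not increase, so it stays equal to $h_{\max}(x)$ until $[y,x]$ meets a corner $v$. Thus $h_{\max}(x)=h_0(v)+H(x-v)$. So the graph of $h_{\max}$ lies in finitely many planes whose slopes are vertices, and (iii) follows.
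\end{proof}

\section{The skew quadrilateral}\label{skew}

We now show that facets exist in one model problem, which will serve as a barrier for all others.

Let $0$ be a vertex of $\N$, with $\sigma(0)=0$. Let $Q\subset\N$ be a convex quadrilateral with vertices $0,q_1,q_3,q_2$ in cyclic order. Put
\[
\ell_0=0,\qquad\ell_1=q_1\cdot x,\qquad\ell_2=q_2\cdot x,\qquad\ell_3=q_3\cdot x-1,
\]
and $D=\{\max(\ell_0,\ell_3)<\min(\ell_1,\ell_2)\}$. In coordinates where $q_1=(1,0)$, $q_2=(0,1)$ and $q_3=(a,b)$, this is the quadrilateral with corners
\[
v_0=0,\qquad v_1=(0,1/b),\qquad v_2=(1/a,0),\qquad v_3=(1,1)/(a+b-1).
\]
As boundary values we take $\min(\ell_1,\ell_2)$, which equals $\ell_j$ on the two sides at $v_j$. Let $g$ be the minimizer and $g_k$ its smooth approximations. All of them lie between $\max(\ell_0,\ell_3)$ and $\min(\ell_1,\ell_2)$.

\paragraph{The Legendre transform.}
Each $g_k$ is in $C^1(\overline D)$, with $\nabla g_k(v_j)=\nabla\ell_j$. On open sides this is the usual boundary estimate for \eqref{EL}. At $v_0$, let $\psi=2(x_1+x_2)-|x|$. Its Hessian has eigenvalues $0$ and $-1/|x|$, so $\psi^{1+\alpha}$ is a supersolution of the linear equation \eqref{EL} for small $\alpha=\alpha_k>0$. Thus $g_k=O(|x|^{1+\alpha})$, and rescaling gives $\nabla g_k\to0$ at $v_0$. The other corners are treated in the same way.

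The two-sided bound shows that $\nabla g_k$ maps each side of $D$ into the corresponding edge of $Q$. So it maps $\partial D$ to $\partial Q$ with degree $\pm1$. By the local structure of solutions, it is a diffeomorphism from $D$ onto $\mathring Q$. Define $u_k(p)=p\cdot x-g_k(x)$, where $p=\nabla g_k(x)$. Then $\nabla u_k=x$, and \eqref{EL} becomes the linearized Monge--Amp\`ere equation
\be\label{LMA}
L_ku_k=0,\qquad L_k=\operatorname{tr}(M_kD^2)=\operatorname{div}(M_k\nabla),
\ee
where $M_k$ is the cofactor matrix of $D^2\sigma_k$. The boundary values of $u_k$ are affine on each edge, vanish at $0,q_1,q_2$, and equal $1$ at $q_3$. So $u_k>0$ in $\mathring Q$.

For $p\in\mathring Q$, the restriction of $g_k-p\cdot x$ to $\partial D$ has local minima exactly at $v_1,v_2$ and local maxima exactly at $v_0,v_3$. By (C2), the critical point lies on a path from $v_1$ to $v_2$ on which this function is at most $-u_k(p)$. It also lies on a path from $v_0$ to $v_3$ on which the function is at least $-u_k(p)$, and every path from $v_1$ to $v_2$ meets that one. So $-u_k(p)$ is a minimax value, and $u_k$ converges uniformly to
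\be\label{minimax}
u(p)=\sup_\gamma\ \min_{x\in\gamma}\,\big(p\cdot x-g(x)\big),
\ee
where $\gamma$ runs over the paths in $\overline D$ from $v_1$ to $v_2$.

\begin{lemma}\label{support}
Let $V=\{x\in D:g(x)>0\}$. If $x\in V$, then $u(p)\le p\cdot x$ for all small $p\in\mathring Q$. For $\xi$ in the cone spanned by $\mathring Q$,
\[
\lim_{\eps\downarrow0}u(\eps\xi)/\eps=\inf_{x\in V}\xi\cdot x.
\]
\end{lemma}

\begin{proof}
Every $\gamma$ meets the ray from $0$ through $x$, and $g$ is nondecreasing on this ray because $\nabla g\in Q$. At points $y\in[0,x]$ we have $p\cdot y-g(y)\le p\cdot x$. Beyond $x$ this quantity is negative when $p$ is small. This proves the first claim, and the upper bound in the second.

By the maximum principle every component of $V$ reaches the sides at $v_3$ at a point where $g>0$. So $V$ is connected, and convex by Lemma \ref{convex}. The rest of its boundary is a path from $v_1$ to $v_2$ on which $g=0$. This path gives the lower bound.
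\end{proof}

So $g$ vanishes near $v_0$ as soon as $u$ grows linearly at $0$. We need a Hopf lemma at a vertex. It fails for uniformly elliptic equations, and will come from the degeneracy of \eqref{LMA}.

\paragraph{Interior positivity.}
We first need a lower bound independent of $k$. The Harnack inequality of Caffarelli and Guti\'errez \cite{CG} requires control of $\det D^2\sigma_k$, which we lack. In the plane, Moser's logarithmic estimate and the maximum principle suffice.

\begin{lemma}\label{positive}
We have $u>0$ in $\mathring Q$.
\end{lemma}

\begin{proof}
Write $p=(s,t)$ and $w=\log u_k$. Take concentric disks $B_\rho\subset B_{2\rho}\subset B_{3\rho}\Subset\mathring Q$. The $\sigma_k$ are convex and uniformly Lipschitz near $\overline B_{3\rho}$, so $\int_{B_{3\rho}}|D^2\sigma_k|\le C$. Testing \eqref{LMA} with $\eta^2/u_k$, for a cutoff $\eta$, gives
\[
\int_{B_{2\rho}}M_k\nabla w\cdot\nabla w\le4\int M_k\nabla\eta\cdot\nabla\eta\le C.
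\]
Let $(X,Y)=\nabla\sigma_k$. Up to sign, the components of $M_k\nabla w$ are $\det(\nabla w,\nabla Y)$ and $\det(\nabla w,\nabla X)$. The coarea formula and the Cauchy--Schwarz inequality for $M_k$ therefore give
\be\label{coarea}
\int_\R\int_{\{w=\lambda\}\cap B_{2\rho}}\big(|dX|+|dY|\big)\,d\lambda\le C.
\ee

Let $\lambda$ be a regular value taken by $w$ in $B_\rho$. By the maximum principle its level curves are not closed, so one of them joins a point $p\in B_\rho$ to a point $p'\in\partial B_{2\rho}$. For large $k$, strict convexity of $\sigma$ gives
\[
\tfrac12\big(\nabla\sigma_k(p)-\nabla\sigma_k(p')\big)\cdot(p-p')\ge\sigma_k(p)+\sigma_k(p')-2\sigma_k\big(\tfrac{p+p'}2\big)\ge c>0.
\]
So the inner integral in \eqref{coarea} is bounded below, and the oscillation of $w$ on $B_\rho$ is bounded independently of $k$.

Finally, $u_k$ dominates the plane which vanishes at $q_1,q_2$ and equals $1$ at $q_3$. This gives a uniform positive lower bound near $q_3$, and a chain of disks carries it to any point of $\mathring Q$.
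\end{proof}

\paragraph{Linear growth at the vertex.}

\begin{theorem}\label{barrier}
If the vertex $0$ is rounded, then $g=0$ in a neighborhood of $v_0$ in $D$.
\end{theorem}

\begin{proof}
Choose new linear coordinates $(s,t)$ and $t_1>0$ so that
\[
T=\{|s|\le2t,\ 0<t\le t_1\}\subset\mathring Q.
\]
Write $\tau=\tau_0$. By roundedness we can decrease $t_1$ so that
\[
\beta:=\tau(1,1)+\tau(-1,1)-2\sigma(0,t_1)/t_1>0.
\]
By Lemma \ref{positive} there is a constant $A$ such that $Au_k\ge t_1$ on the top side of $T$ for all large $k$. On $T$ put
\[
w=(t-|s|-Au_k)_+,\qquad I(t)=\int w(s,t)\,\partial_s^2\sigma_k(s,t)\,ds.
\]
Then $w=0$ for $|s|\ge t$, and $I(0+)=I(t_1)=0$.

The function $w+|s|=\max(t-Au_k,s,-s)$ is a maximum of three solutions of \eqref{LMA}, hence a subsolution. In the sense of distributions, therefore,
\[
L_kw\ge-L_k|s|=-2\,\partial_t^2\sigma_k\,\delta_{\{s=0\}}.
\]
Test this with a smooth function $\varphi(t)\ge0$ compactly supported in $(0,t_1)$. No cutoff in $s$ is needed, as $w$ vanishes for $|s|\ge t$. Since $L_k$ is symmetric and $L_k\varphi=\varphi''\,\partial_s^2\sigma_k$, we obtain $I''\ge-2\partial_t^2\sigma_k(0,t)$. Thus $I(t)+2\sigma_k(0,t)$ is convex, and
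\[
I(t)+2\sigma_k(0,t)\le2(1-t/t_1)\sigma_k(0,0)+2(t/t_1)\sigma_k(0,t_1).
\]
On the other hand, $w\ge t-|s|-Au_k$, and integration by parts gives
\[
I(t)+2\sigma_k(0,t)\ge\sigma_k(t,t)+\sigma_k(-t,t)-A\int_{-t}^tu_k\,\partial_s^2\sigma_k\,ds.
\]
By convexity,
\[
\int_{-t}^t\partial_s^2\sigma_k\,ds\le\frac{\sigma_k(2t,t)-\sigma_k(t,t)+\sigma_k(-2t,t)-\sigma_k(-t,t)}{t}.
\]
As $k\to\infty$, the right side tends to a quantity bounded by a constant $B$ independent of $t$, because $\tau$ is finite.

Combine the three inequalities, let $k\to\infty$, and use $\sigma\ge\tau$. We get
\[
AB\max_{|s|\le t}u(s,t)\ge\beta t\qquad(0<t<t_1).
\]
By Lemma \ref{support}, the points where $g>0$ stay a positive distance away from $0$.
\end{proof}

\section{Arctic curves}

\paragraph{Wedges.}
The barrier shows that a minimizer can rise from a plane inside a wedge only by forming a crease.

\begin{lemma}\label{wedge}
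Let $0$ be a rounded vertex. Let $q_1,q_2$ be the far endpoints of the segments in which two different rays from $0$ meet $\N$. Let $V\subset\{q_1\cdot x>0,\ q_2\cdot x>0\}$ be a bounded open set with $0\in\partial V$. Suppose that $h$ is minimal and positive in $V$, and vanishes on $\partial V$ near $0$.

Then $q_1,q_2$ lie on one edge of $\N$. If $e$ is its outer normal, then $H(e)>0$ and
\be\label{tent}
h(x)\le\min(q_1\cdot x,q_2\cdot x)\quad\text{in $V$ near }0.
\ee
For all small $t>0$, the point $te$ lies in $V$ and gives equality in \eqref{tent}.
\end{lemma}

\begin{proof}
Extended by zero, $h$ is admissible in a disk around $0$. Each $q_i$ lies on an edge not containing $0$. Let $e_i$ be its outer normal, scaled so that $H(e_i)=q_i\cdot e_i=1$. Since $h$ vanishes at $x-(q_i\cdot x)e_i$, we get \eqref{tent}.

Next, no bound of the form \eqref{tent} can hold with linearly independent slopes $q_1',q_2'\in\N$ whose midpoint is in $\Ni$. Otherwise choose $q_3\in\N$ just beyond the midpoint, and form $D$ and $g$ from the quadrilateral $0,q_1',q_3,q_2'$. For small $\eps$ we have $h\le\eps g(x/\eps)$ on the boundary of $V\cap\eps D$, a set which contains all points of $V$ near $0$. Proposition \ref{comparison} and Theorem \ref{barrier} then give $h\le0$ in $V$ near $0$, a contradiction.

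In particular $q_1,q_2$ lie on one edge. Scale its normal so that $H(e)=1$. Suppose that $h(te)<t$ for some small $t$, and let $q$ lie in the open segment $(q_1,q_2)$. On the line $q\cdot x=t$, the right side of \eqref{tent} is less than $t$ except at $te$. So $h\le\lambda t$ on the part of this line in the wedge, for some $\lambda\in(0,1)$. By the maximum principle, $h\le\lambda q\cdot x$ in $V\cap\{q\cdot x<t\}$. Two different choices of $q$ give a bound of the excluded form.
\end{proof}

When $V\subset\Omega$ and $h$ is the minimizer, Lemma \ref{crease} applies at $te$. So there is then an extremal segment in direction $e$ from the tip of the wedge to a corner near which $h$ is not affine.

\paragraph{General polygons.}
A corner $v$ is \emph{natural} if $h_0$ agrees on its two sides with a plane $\ell_v$ whose slope $p_v$ is a vertex, and $\overline\Omega$ coincides near $v$ with $v+C_{p_v}$ or with $v-C_{p_v}$. We call $v$ \emph{lower} in the first case and \emph{upper} in the second. A \emph{chord} is a segment with ends on $\partial\Omega$ and interior in $\Omega$.

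\begin{theorem}\label{freeze}
Let $p$ be a rounded vertex.
\begin{enumerate}
\item[(i)] If $v$ is a natural corner with $p_v=p$, then $h=\ell_v$ near $v$, except possibly when $\N$ is a triangle and an extremal chord issues from $v$.
\item[(ii)] The arcs of the facets of slope $p$ are $C^1$ outside a finite set.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $p=0$.

(i) By reflection and translation, assume that $v=0$ is lower and $\ell_v=0$. Then $h\ge0$ near $v$. If $h$ does not vanish near $v$, apply Lemma \ref{wedge} to the set $\{h>0\}$ near $v$, with $q_1,q_2$ the vertices adjacent to $p$. They lie on one edge, so $\N$ is a triangle. The remark after the lemma gives the chord.

(ii) Let the facet lie in the plane $\ell$, and let $y\in\Omega$ be a kink of $g_+$. By the proof of Theorem \ref{facets}, we may discard finitely many $y$ and assume that near $y$ the set $\{h>\ell\}$ is the convex set above the graph. It is locally invariant under translation by $C_p$, so its inner normals at $y$ lie in the cone spanned by $\N$. Lemma \ref{wedge} applies. It gives a corner $z$ and an edge normal $e$, with $H(e)>0$, such that
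\[
y=z-te,\qquad\ell(y)=h_0(z)-tH(e)
\]
for some $t$. As $\ell$ is constant, $y$ is determined by $\ell$, $z$ and $e$. So there are finitely many kinks. The arc $g_-$ is handled by reflection.
\end{proof}

\paragraph{Diamonds and hexagons.}
We call $(\Omega,h_0)$ an \emph{Aztec polygon} if $\Omega$ is convex, all corners are natural and no chord is extremal.

In this case $h\ge\ell_v$ on $\overline\Omega$ if $v$ is lower, and $h\le\ell_v$ if $v$ is upper. On $\partial\Omega$, equality holds only on the two sides at $v$, since any other point of equality would give an extremal chord. So the planes $\ell_v$ are distinct.

Lower and upper corners alternate, because a side cannot be extremal in both orientations. The slopes at the two ends of a side are the two ends of an edge, so the $p_v$ run cyclically through the vertices of $\N$. The exterior angle of $\Omega$ at $v$ equals the angle of $\N$ at $p_v$. Summing the angles leaves two cases: $\N$ and $\Omega$ are both quadrilaterals, or $\N$ is a triangle and $\Omega$ is a hexagon. The first case is, after normalization, the problem of Section \ref{skew} with $Q=\N$.

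\begin{theorem}\label{arctic}
Let all vertices of $\N$ be rounded, and let $(\Omega,h_0)$ be an Aztec polygon. Then
\[
W=\{x\in\Omega:h(x)\ne\ell_v(x)\text{ for all corners }v\}
\]
is a nonempty convex open set. Its boundary is a $C^1$ curve which is tangent to every side and contains no corner. The sets $\{h=\ell_v\}\cap\Omega$ are pairwise disjoint, and each contains all points of $\Omega$ near its corner.

At a.e.\ point of $W$, the slope $\nabla h$ is not a vertex. If $\sigma$ has infinite slope along the open edges, then $\nabla h\in\Ni$ a.e.\ in $W$.
\end{theorem}

\begin{proof}
By Theorem \ref{freeze}, $h=\ell_v$ near each corner $v$. Let $W_v=\{h\ne\ell_v\}\cap\Omega$. Each of its components reaches the boundary arc on which $h_0\ne\ell_v$, so $W_v$ is connected. By Lemma \ref{convex} it is convex.

We claim that $W_v$ has a unique supporting line at each boundary point $y$ other than a corner of $\Omega$. This is clear if $y$ is on a side not adjacent to $v$. Otherwise $h=\ell_v$ on $\partial W_v$ near $y$. Two supporting lines would allow us to apply Lemma \ref{wedge}, as in the last proof. This would give a corner near which $h$ is not affine, and there is none.

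Next suppose that $h=\ell_v=\ell_{v'}$ at a point $y\in\Omega$, with $v\ne v'$. If one corner is lower and the other upper, then the two planes are ordered in $\Omega$ and touch at $y$. They would coincide, which is false. If both are lower, then
\[
f:=h-\tfrac12(\ell_v+\ell_{v'})\ge\tfrac12|\ell_v-\ell_{v'}|.
\]
By Lemma \ref{convex}, $f$ vanishes on the whole chord $\{\ell_v=\ell_{v'}\}$. So $h$ has a kink at the ends of this chord. That is impossible, because $h$ is affine on the sides and near the corners. The case of two upper corners is symmetric.

The sets $\Omega\setminus W_v$ are thus disjoint, nonempty and closed in $\Omega$. As $\Omega$ is connected, the convex open set $W=\bigcap W_v$ is nonempty. Near a point of $\partial W\cap\Omega$ it coincides with one $W_v$. At a point of $\partial W$ on a side, all the $W_v$ have the same half-plane as tangent cone, and hence so does $W$. Therefore $\partial W$ is $C^1$.

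Consider a side $[v,v']$. The set $\overline W_v$ contains the points of this side near $v'$, but none near $v$. Its point on the side closest to $v$ is a limit of points of $\partial W_v\cap\Omega\subset\partial W$. So $\partial W$ touches the side.

Finally we use Theorem \ref{facets}. In a hexagon, opposite corners have the same slope and their two planes contain all six corners. In a quadrilateral, $\ell_v$ contains three corners. The parallel plane through the fourth does not meet the graph of $h$ over $\Omega$: in the notation of Section \ref{skew}, $g\le\min(\ell_1,\ell_2)<g(v_3)$ in $D$. So only the planes $\ell_v$ contribute in Theorem \ref{facets}(i), and the last claims follow.
\end{proof}

\section{The tangent plane method}

In this section $\sigma$ is smooth with positive definite Hessian on $\N'=\Ni\setminus G$, where $G$ is a finite set of \emph{gas slopes}. We do not assume roundedness. The \emph{liquid region} $\LL$ is the set of points of $\Omega$ near which $h$ is smooth with $\nabla h\in\N'$. On $\LL$, the \emph{intercept} of the tangent plane is $c=h-x\cdot\nabla h$.

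\paragraph{Small circles.}
The gradient map is controlled at $\partial\LL$ by a length--area argument.

\begin{lemma}\label{circles}
Let $K\subset\N'$ be compact and $y\in\overline\Omega\setminus\LL$. For all small $r$ outside a set of finite measure $dr/r$, there are infinitely many $k$ for which $\nabla h_k$ takes no value in $K$ on $\Gamma_r=\Omega\cap\partial B_r(y)$. The same is true of every subsequence of $(h_k)$.
\end{lemma}

\begin{proof}
Let $0<3\delta<\dist(K,\R^2\setminus\N')$, and let $K'$ be the closed $\delta$-neighborhood of $K$. Where $\nabla h_k\in K'$, equation \eqref{EL} is elliptic uniformly in $k$, so $|D^2h_k|^2\le C|\det D^2h_k|$. Lemma \ref{count} and the area formula give $\int_{\{\nabla h_k\in K'\}}|D^2h_k|^2\le C$.

Let $\lambda_k(r)$ be the integral of $|D^2h_k|$ over $\Gamma_r\cap\{\nabla h_k\in K'\}$. Then $\int\lambda_k^2\,dr/r\le C$. By Fatou's lemma, $\liminf_k\lambda_k(r)<\delta$ outside a set of finite measure $dr/r$.

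Fix a small $r$ with this property, and suppose the conclusion fails. Since $\Gamma_r$ is connected, along a subsequence there are $p_k\in K$ with
\be\label{small}
|\nabla h_k-p_k|<\delta\quad\text{on }\Gamma_r.
\ee
There are three cases.

If $y\in\Omega$, the maximum principle for derivatives extends \eqref{small} to $B_r(y)$. The equations there are uniformly elliptic with uniformly smooth coefficients. Interior estimates give $y\in\LL$, a contradiction.

If $y$ is on an open side, let $e$ be the unit vector along it with $\partial_eh_0=H(e)$. Integrating $\nabla h_k$ along $\Gamma_r$ gives $2rH(e)\le2r\,p_k\cdot e+\pi r\delta$. This contradicts $H(e)-p_k\cdot e>3\delta$.

If $y$ is a corner, apply the previous case to $K'$ and the present subsequence, at an endpoint of $\Gamma_r$. It gives a small arc crossing $\Gamma_r$ on which some $\nabla h_k$ avoids $K'$. This contradicts \eqref{small}.
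\end{proof}

\paragraph{The branched cover.}

\begin{theorem}\label{cover}
We have $\nabla h\in\partial\N\cup G$ a.e.\ outside $\LL$. If $\LL$ is nonempty, then:
\begin{enumerate}
\item[(i)] The map $\nabla h:\LL\to\N'$ is a proper, orientation reversing branched cover with finitely many branch points. Its degree is at most $n-2$, and at most $n/2-1$ if $\Omega$ is simply connected.
\item[(ii)] Let $\Sigma\to\N$ be the compact cover obtained by adding circles over $\partial\N$ and points over $G$. The intercept extends continuously to $\Sigma$. In $\LL$, away from branch points, it satisfies
\be\label{intercept}
\sigma_{tt}c_{ss}-2\sigma_{st}c_{st}+\sigma_{ss}c_{tt}=0.
\ee
\item[(iii)] At each point of $\partial\Sigma$, with slope $p$, we have $c=h_0(v)-p\cdot v$ for some corner $v$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ and $y$ be as in Lemma \ref{circles}. By Lemma \ref{approx}, for a.e.\ radius given by Lemma \ref{circles} we have $\nabla h\notin\mathring K$ a.e.\ on $\Gamma_r$. The other radii have density zero at $0$. So $y$ is not a density point of $\{\nabla h\in\mathring K\}$, which proves the first claim. By continuity, these $\Gamma_r$ also miss $\{x\in\LL:\nabla h\in\mathring K\}$ entirely.

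(i) Let $K$ be a closed disk, and let $V$ be a component of $\{x\in\LL:\nabla h\in\mathring K\}$. If $V$ accumulated at a point $y\notin\LL$, it would meet all small circles around $y$. So $V$ is relatively compact in $\LL$, and $\nabla h:V\to\mathring K$ is proper.

It follows that $h$ is not affine on any component of $\LL$, since that component would itself be such a $V$. As $h$ solves its Euler--Lagrange equation in $\LL$, the map $\nabla h$ is open, discrete and orientation reversing. So each $V$ maps onto $\mathring K$. By Lemma \ref{count} and Sard's theorem there are finitely many $V$. Hence $\nabla h$ is proper, and its degree $d$ obeys the stated bounds.

Exhaust $\N'$ by domains bounded by $|G|+1$ curves which avoid the critical values. The preimage of such a domain is planar and has at most $d(|G|+1)$ boundary curves. Its Euler characteristic is therefore bounded, and the Riemann--Hurwitz formula bounds the number of branch points.

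(ii) We have $dc=-x\cdot dp$, so $c$ is Lipschitz for the path metric lifted from $\N$ and extends to $\Sigma$. Equation \eqref{intercept} is the Legendre transform of the Euler--Lagrange equation.

(iii) At every point of $\LL$, the function $h$ minus its tangent plane has a crossing. Apply Lemma \ref{corner} with $\tilde h=h$, and let the slope tend to $\partial\N$.
\end{proof}

In isothermal coordinates for the metric $D^2\sigma$, equation \eqref{intercept} is the equation $\nabla\cdot\kappa\nabla c=0$ of \cite{KP}. Branch points are removable for bounded solutions, so $c$ is determined by its values on $\partial\Sigma$ and over $G$. By (iii) and continuity, there are only finitely many possibilities for $c|_{\partial\Sigma}$.

Thus, apart from finitely many discrete choices, the only unknowns are the positions of the branch points and the intercepts at the gas slopes. Given these, the liquid part of the minimizer is found from a linear Dirichlet problem, through
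\be\label{envelope}
x=-\nabla c(p),\qquad h(x)=c(p)+p\cdot x.
\ee

\paragraph{Envelopes of lines.}
For a quadrilateral without gas slopes there are no unknowns.

\begin{corollary}\label{dirichlet}
Let $(\Omega,h_0)$ be an Aztec quadrilateral, and let $G=\emptyset$. Then $\nabla h:\LL\to\Ni$ is a diffeomorphism. The intercept is the unique continuous solution of \eqref{intercept} which is affine on each edge and equals $\ell_v(0)$ at $p_v$. If the vertices are rounded, the arc of the arctic curve facing $v$ is the envelope of the lines
\[
\xi\cdot x+\partial_\xi c(p_v)=0,\qquad\xi\in\Ni-p_v.
\]
\end{corollary}

\begin{proof}
Use Section \ref{skew} with $Q=\N$. By interior estimates $u_k\to u$ in $C^\infty_{\rm loc}(\Ni)$. So $-u$ solves the Dirichlet problem, and it is the only solution by the maximum principle.

Since $u$ is not affine, $D^2u$ is invertible at some $p$. Near $\nabla u(p)$ the maps $\nabla h_k=(\nabla u_k)^{-1}$ converge smoothly, so $\LL\ne\emptyset$. By Theorem \ref{cover} the degree is $1$, and $\nabla h$ is a diffeomorphism. Passing to the limit in $h_k-x\cdot\nabla h_k=-u_k(\nabla h_k)$ gives $c=-u$. By Lemma \ref{support}, the given lines are the supporting lines of the arc.
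\end{proof}

These lines are limits of the lines in which the tangent planes cut the frozen plane $\ell_v$. So the tangent plane method presents the arctic curve as an envelope of lines, the form it takes in the tangent method of \cite{CS}. With $c=-u$ defined by \eqref{minimax}, this formula needs no smoothness of $\sigma$.

\section{Limit shape examples}\label{examples}

\subsection{Lipschitz height functions}

Fix an integer $r\ge1$ and convex functions $V_1,V_2:\{0,\dots,r\}\to\R$, extended to $[0,r]$ by linear interpolation. Consider functions $\phi:\Z^2\to\Z$ whose increments $\phi(x+e_i)-\phi(x)$ lie in $\{0,\dots,r\}$, with weight
\[
\exp\Big(-\sum_{x,i}V_i\big(\phi(x+e_i)-\phi(x)\big)\Big).
\]
Here $\N=[0,r]^2$. The case $r=1$ is square ice. After subtracting a plane, even values of $r$ give uniformly random Lipschitz functions, as well as the solid-on-solid and discrete Gaussian models with bounded increments, at any temperature.

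We use the following results of \cite{Sh,LT}. Let $Z_m(p)$ be the partition function of an $m\times m$ box with boundary values $\lfloor p\cdot x\rfloor$. Then $\sigma(p)=-\lim m^{-2}\log Z_m(p)$ exists and is strictly convex on $\Ni$. Being bounded, it extends continuously to $\N$. Further, let $h_0$ be defined on $\R^2$ with gradient in $\N$, and sample $\phi_m$ in $m\Omega$ with the values $\lfloor mh_0(x/m)\rfloor$ outside. Then $\phi_m(mx)/m$ converges in probability to the minimizer of \eqref{var}.

\begin{proposition}\label{lattice}
For all $r,V_1,V_2$, every vertex of $\N$ is rounded and $P\subset\Z^2$. If $V_1=V_2=0$, then $P$ consists of the four vertices.
\end{proposition}

\begin{proof}
By Jensen's inequality, each configuration counted in $Z_m(s,t)$ has energy at least $m^2(V_1(s)+V_2(t))-O(m)$. It is determined by its level lines, which are monotone lattice paths with prescribed ends. Concatenating them gives a word with $sm^2+O(m)$ steps of one kind and $tm^2+O(m)$ of the other. Counting words, we get
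\be\label{lower}
\sigma(s,t)\ge V_1(s)+V_2(t)-E(s,t),
\ee
where $E(s,t)=(s+t)\log(s+t)-s\log s-t\log t$.

Now let $j\in\{0,\dots,r-1\}$, $s,t>0$ and $s+t<1$. In $Z_m(s,j+t)$, keep only the functions $\psi+jx_2$ for which $\psi$ has increments in $\{0,1\}$ in the three directions $e_1$, $e_2$, $e_1+e_2$. They all have energy $m^2(V_1(s)+V_2(j+t))+O(m)$. These $\psi$ are the height functions of lozenge tilings, whose entropy per site is \cite{CKP}
\[
\Lambda(s,t)=\lambda(s)+\lambda(t)-\lambda(s+t),\qquad\lambda(s)=-\int_0^s\log(2\sin\pi\theta)\,d\theta.
\]
Therefore
\be\label{upper}
\sigma(s,j+t)\le V_1(s)+V_2(j+t)-\Lambda(s,t).
\ee

Since $\Lambda(\eps s,\eps t)/\eps\to E(s,t)$, the two bounds agree to first order at $0$, and
\[
\tau_0(s,t)=V_1'(0)s+V_2'(0)t-E(s,t).
\]
So $0$ is rounded. The bounds also agree on the edge $s=0$. For $0<t<1$ we have $\Lambda(s,t)/s\to\infty$ as $s\downarrow0$, so $\sigma$ has no subgradient at $(0,j+t)$.

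Reflections of the lattice replace $V_i$ by $V_i(r-\cdot)$ or exchange $V_1$ and $V_2$. They give the other vertices and edges. If $V_1=V_2=0$, then $\sigma=0$ on $\partial\N$. A subgradient at one point of an open edge would then be a subgradient along the whole edge, so there is none.
\end{proof}

\begin{corollary}
Consider any of these models in a polygon with horizontal and vertical sides, where $h_0$ has slope $0$ or $r$ along each side. The limit shape is affine near every convex corner. Up to a null set, its frozen part $\{\nabla h\in\partial\N\}$ lies in finitely many planes of integer slope through corners. The part with slope in $\{0,r\}^2$ is a finite union of facets with piecewise $C^1$ arcs, and for uniform weights this is the whole frozen part.

In the unit square with domain wall boundary values $h_0=rx_1x_2$, the four corner facets are cut off by a convex $C^1$ curve tangent to all four sides.
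\end{corollary}

\begin{proof}
At a convex corner the two sides span a plane $\ell$ whose slope is a vertex. If the corner is natural, Theorem \ref{freeze} applies. If not, monotonicity in the two coordinate directions gives both $h\ge\ell$ and $h\le\ell$ nearby. The statements on the frozen part follow from Theorems \ref{facets} and \ref{freeze} and Proposition \ref{lattice}.

In the square all corners are natural. No chord is extremal, because $rx_1x_2$ has gradient in $\Ni$ throughout $\Omega$. So Theorem \ref{arctic} applies.
\end{proof}

\subsection{Surface tensions without facets}

Let $\N=[0,1]^2$, $\Omega=(0,1)^2$ and $h_0=x_1x_2$. Let $\sigma(s,t)=a(s)+a(t)$ with $a$ strictly convex. By Jensen's inequality on horizontal and vertical lines, the minimizer is $h=x_1x_2$, which has no facets. For $a(s)=s^2$ the functions $\tau_p$ are finite but linear. For $a(s)=s\log s+(1-s)\log(1-s)$ they equal $-\infty$. So Theorem \ref{arctic} can fail when roundedness is violated in either of these two ways.

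\end{document}
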